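\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,booktabs}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal A}
\newcommand{\hA}{\widehat A}
\newcommand{\hP}{\widehat P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\CF}{\mathbf{CF}^-}
\newcommand{\CFa}{\widehat{\mathit{CF}}}
\newcommand{\HFa}{\widehat{\mathit{HF}}}
\newcommand{\CFA}{\mathit{CFA}^-}
\newcommand{\CFAc}{\mathbf{CFA}^-}
\newcommand{\CFAa}{\widehat{\mathit{CFA}}}
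\newcommand{\CFD}{\mathit{CFD}^-}
\newcommand{\CFDa}{\widehat{\mathit{CFD}}}
\newcommand{\CFDD}{\mathit{CFDD}^-(\mathbb I)}
\newcommand{\DT}{\boxtimes}
\newcommand{\one}{\mathbf 1}
\newcommand{\al}{\boldsymbol\alpha}
\newcommand{\be}{\boldsymbol\beta}
\newcommand{\ga}{\boldsymbol\gamma}
\newcommand{\op}[1]{\langle #1\rangle}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{The pairing theorem for bordered $\mathit{HF}^-$ with torus boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lipshitz, Ozsv\'ath and Thurston associated weighted modules to 3-manifolds with torus boundary, and announced a pairing theorem recovering $\mathit{HF}^-$ from them. We prove that theorem, as an ungraded statement over $\F_2[[U]]$. We also give versions of it that involve no choice of diagonals, and show that $\mathit{HF}^-$ is invariant under genus one mutation.
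\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Heegaard Floer complex $\CF(Y)$ of a closed 3-manifold is a finitely generated free complex over $\F[[U]]$, where $\F=\Z/2$~\cite{OS04}. Bordered Floer homology~\cite{LOT18} reconstructs its $U=0$ specialization from the two pieces of a manifold cut along a surface. When the surface is a torus, Lipshitz, Ozsv\'ath and Thurston~\cite{LOT21,LOT23} extended the invariants of the pieces to all orders in $U$. They construct
\begin{itemize}
\item a weighted $A_\infty$-algebra $\cA_-$;
\item a weighted right module $\CFA(Y)$ over $\cA_-$, for each bordered manifold $Y$ with torus boundary; and
\item a type $D$ structure $\CFD(Y)=\CFA_{U=1}(Y)\DT\CFDD$, whose definition uses a choice of weighted diagonals~\cite{LOT20}.
\end{itemize}
Their main theorem is that these are invariants of $Y$. They also state a pairing theorem but defer its proof, and their computations of surgeries and cables are conditional on it. We know of no proof in the literature, and the purpose of this paper is to give one.

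Throughout, $\CF(Y)$ is the sum over all $\mathrm{spin}^c$ structures.

\subsection{First pairing theorem}
Let $\cA$ and $M(Y)$ be the results of setting $U=1$ in $\cA_-$ and $\CFA(Y)$. Then $\cA$ is a curved $A_\infty$-algebra over $R=\F[[t]]$, where $t$ records the weight. It has an anti-automorphism $\sigma$ that exchanges the chords $\rho_1$ and $\rho_3$ and fixes $\rho_2$ and $\rho_4$. So a right module $M$ determines a left module $M^\sigma$.

We write $Y_2\cup Y_1$ for the manifold obtained by gluing bordered Heegaard diagrams for $Y_2$ and $Y_1$, as in~\cite{LOT23}. We write $-Y_1\cup Y_2$ for the manifold obtained by reversing the orientation of $Y_1$ and gluing by the two parametrizations.

\begin{theorem}\label{thm:first}
For any bordered 3-manifolds $Y_1$ and $Y_2$ with torus boundary, there are homotopy equivalences
\[
\CF(Y_2\cup Y_1)\simeq M(Y_2)\otimes_\cA M(Y_1)^\sigma,
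\qquad
\CF(-Y_1\cup Y_2)\simeq\Mor_\cA\bigl(M(Y_1),M(Y_2)\bigr),
\]
under which $U$ corresponds to $t$.
\end{theorem}

Here $\otimes_\cA$ is the completed bar tensor product (Section~\ref{sec:modules}) and $\Mor_\cA$ is the complex of unital weighted morphisms. No diagonals are involved.

\subsection{The type D module}
Let $EY$ be $Y$ with its parametrization composed with the elliptic involution of the torus. A rescaling lets us view $\CFD(Y)$ as a twisted complex over $\cA$, and so form the left module $\cA\DT\CFD(Y)$.

\begin{theorem}\label{thm:D}
For any weighted algebra diagonal and module diagonal primitive, there is a homotopy equivalence of weighted modules
\[
\cA\DT\CFD(Y)\simeq M(EY)^\sigma.
\]
\end{theorem}

In particular, this module does not depend on the algebra diagonal. The dependence of $\CFD$ on that choice was left open in~\cite[Section 7.3]{LOT23}.

\subsection{Second pairing theorem}
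Because of the involution in Theorem~\ref{thm:D}, our argument identifies the box product of~\cite{LOT23} with the Floer complex of $Y_2\cup EY_1$. The following theorem removes the involution.

\begin{theorem}\label{thm:mutation}
There is a homotopy equivalence $\CF(Y_2\cup EY_1)\simeq\CF(Y_2\cup Y_1)$.
\end{theorem}

The result is the pairing theorem, in both of the forms stated in~\cite[Sections 1.4 and 1.5]{LOT23}.

\begin{theorem}\label{thm:second}
For any bordered 3-manifolds $Y_1$ and $Y_2$ with torus boundary, and any choice of weighted diagonals, there are homotopy equivalences over $\F[[U]]$
\[
\CF(Y_2\cup Y_1)\simeq\CFAc(Y_2)\DT\CFD(Y_1)\simeq\bigl(\CFA_{U=1}(Y_1)\otimes\CFAc(Y_2)\bigr)\DT\CFDD.
\]
\end{theorem}

We do not cut holomorphic curves along a neck separating $Y_1$ from $Y_2$. Instead, we place both manifolds on one bordered Heegaard triple, with a single set of $\alpha$-arcs. Counting triangles gives a chain map, and to see that it is an equivalence it suffices to work modulo $U$. The diagonals are handled separately, by obstruction theory.

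Section~\ref{sec:D} proves Theorem~\ref{thm:D}. Section~\ref{sec:triangles} studies the triangle maps, using the analytic results of~\cite{LOT23}. Section~\ref{sec:pairing} proves Theorem~\ref{thm:first}, and Section~\ref{sec:mutation} proves Theorems~\ref{thm:mutation} and~\ref{thm:second}.

\begin{remark}
All of our equivalences are ungraded. A graded refinement of Theorem~\ref{thm:second} is announced in~\cite[Section 8.4]{LOT23}; we do not prove it.
\end{remark}

\subsection*{Related work}
Zemke~\cite{Zem21b,Zem23} has proved a gluing formula for $\mathit{HF}^-$ along tori, using modules over a different algebra, built from the link surgery formula. Those modules are not known to determine $\CFA$. His formula is the main input to Theorem~\ref{thm:mutation}; Theorems~\ref{thm:first} and~\ref{thm:D} do not use it. Hanselman~\cite{Han23} describes $\mathit{HF}^-$ of surgeries on knots by decorated immersed curves.

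For $\HFa$, the morphism form of the pairing theorem is due to Lipshitz, Ozsv\'ath and Thurston~\cite{LOT11}. Theorem~\ref{thm:mutation} for $\HFa$ is due to Hanselman, Rasmussen and Watson~\cite{HRW22}, after Xiu~\cite{Xiu15} treated knot complements. They also saw that the elliptic involution is tied to conjugation symmetry.

Regarding the triangle map as a Yoneda map comes from Auroux~\cite{Aur10}. Section~\ref{sec:hat} is modeled on Cohen's comparison of composition with the pair-of-pants cobordism~\cite{Coh23}. The contractible complex in Lemma~\ref{lem:gamma} is the one familiar from localizations of Fukaya categories of surfaces~\cite{HKK17}.

\section{Background}

\subsection{The torus algebra}
Let $\kk=\F\iota_0\oplus\F\iota_1$. Let $A$ be the algebra generated over $\kk$ by $\rho_1,\rho_3\in\iota_0A\iota_1$ and $\rho_2,\rho_4\in\iota_1A\iota_0$, with relations $\rho_{i+1}\rho_i=0$ for $i\in\Z/4$. It has a basis consisting of the idempotents and the \emph{chords} $\rho_{i\dots j}=\rho_i\rho_{i+1}\cdots\rho_j$. A basis element $b$ has a length $|b|$ and a support $[b]\in\Z^4$. Let $n_4(b)$ be the last entry of $[b]$, and let $\one=(1,1,1,1)$.

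The algebra $\cA_-$ is $A[U]$ with operations $\mu_n^w$ that count tilings of a disk by squares~\cite[Section 3]{LOT21}. We use these properties.
\begin{enumerate}
\item[(a)] $\mu_1^0=0$, $\mu_2^0$ is the product, and $\mu_0^1$ is the sum $W$ of the four chords of length $4$.
\item[(b)] If $U^db$ occurs in $\mu_n^w(a_1,\dots,a_n)$, then $n=2d+2-2w$ and $\sum[a_i]+w\one=[b]+d\one$.
\item[(c)] The non-zero operations $\mu_4^0$ are
\[
\mu_4^0(b\rho_i,\rho_{i-1},\rho_{i-2},\rho_{i-3})=Ub
\quad\text{and}\quad
\mu_4^0(\rho_i,\rho_{i-1},\rho_{i-2},\rho_{i-3}b)=Ub.
\]
\item[(d)] Rotating tilings gives an automorphism $E(\rho_i)=\rho_{i+2}$. Reflecting them gives an anti-automorphism $\sigma(\rho_i)=\rho_{4-i}$. These commute.
\end{enumerate}
On $\cA$ we put $\mu_n=\sum_wt^w\mu_n^w$, and we write $\cA^0$ for the reduction modulo $t$. The basis elements with $n_4=0$ span the torus algebra $\hA$ of~\cite{LOT18}. By (b), the higher operations of $\cA^0$ vanish on $\hA$.

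\subsection{Modules and tensor products}\label{sec:modules}
All weighted modules and morphisms are unital, and are regarded as curved modules and morphisms over $R$. For a weighted module $M$, let $\widehat M$ be its reduction modulo $t$, restricted to $\hA$.

Given a right module $N$ and a left module $L$, let $N\otimes_\cA L$ be the $t$-adic completion of $\bigoplus_nN\otimes(A/\kk)^{\otimes n}\otimes L[t]$, with the bar differential. This construction respects homotopy equivalences. If $L$ is finite-dimensional, the $R$-dual of $N\otimes_\cA L$ is $\Mor_\cA(N,L^\vee)$.

\begin{lemma}\label{lem:lift}
A chain map between complexes of the form $V[[t]]$, or of the form $V[t]/t^n$, that is a quasi-isomorphism modulo $t$ is a homotopy equivalence. The same holds for homomorphisms of weighted modules.
\end{lemma}
\begin{proof}
Since $\kk$ is semisimple, the cone is contractible modulo $t$. Lift a contraction to a morphism $h$. Then $\partial h$ is null-homotopic and congruent to the identity, hence invertible.
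\end{proof}

Let $(P,\delta)$ be a type $D$ structure over the completion of $\cA_-$. By (b), the substitution
\begin{equation}\label{eq:rescale}
U\mapsto t,\qquad b\mapsto t^{n_4(b)}b
\end{equation}
turns $\delta$ into a solution of $\sum_n\mu_n(\delta,\dots,\delta)=0$ over $\cA$. We use both forms of $P$, and identify $U$ with $t$. The reduction modulo $t$ is a type $D$ structure $(\hP,\widehat\delta)$ over $\hA$. The left module $\cA\DT P$ is always defined: by (b), only finitely many terms contribute to each power of $t$.

Call $P$ \emph{bounded} if it is finite-dimensional and long iterates of $\widehat\delta$ vanish. In that case $N\DT P$ is defined for every weighted module $N$, and is functorial in $N$.

\begin{lemma}\label{lem:j}
If $P$ is bounded, the chain map
\[
j\colon N\DT P\to N\otimes_\cA(\cA\DT P),\qquad j(y\otimes x)=\sum y\otimes[b_1|\cdots|b_n]\otimes(1\otimes x'),
\]
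is a homotopy equivalence. Here the sum is over the terms $b_1\otimes\dots\otimes b_n\otimes x'$ of the iterates of $\delta$ on $x$. The same holds over $\hA$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:lift} we may work modulo $t$. Filter $\hP$ so that $\widehat\delta$ vanishes on the graded pieces. On each piece, $j$ is the standard equivalence $N\iota_i\to N\otimes_{\cA^0}\cA^0\iota_i$.
\end{proof}

\subsection{The bordered invariants}\label{sec:invariants}
We use the following results of~\cite{LOT23}.
\begin{itemize}
\item For a provincially admissible diagram $\cH$, $\CFA(\cH)$ is a weighted module, whose homotopy type depends only on the bordered manifold. Write $M(\cH)=\CFA_{U=1}(\cH)$. Then $\widehat M(\cH)$ is $\CFAa(\cH)$.
\item The box product of a weighted module over $\cA$ with $\CFDD$ is a type $D$ structure.
\item If $\cH_2$ is admissible, the last two complexes in Theorem~\ref{thm:second} are homotopy equivalent, and do not depend on the diagrams up to homotopy equivalence~\cite[Section 7.2]{LOT23}.
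\end{itemize}

The operation $m^w(x,a_1,\dots,a_n)$ of $\CFA(\cH)$ carries the power $U^{w+\sum n_4(a_i)}$. Hence $\CFAc(\cH)\DT P=M(\cH)\DT P$ under~\eqref{eq:rescale}. If $\cH$ is admissible then $\CFD(\cH)$ is bounded, since a cycle of arrows in $\widehat\delta$ would give a positive periodic domain.

Two symmetries follow from the construction. Moving the basepoint to the region of $\rho_2$ and relabeling the chords gives a diagram $E\cH$ for $EY$. At $U=1$ the position of the basepoint plays no role, so $M(E\cH)=E^*M(\cH)$. Reversing the orientation of the Heegaard surface, and relabeling by $\sigma$, gives a diagram $\overline\cH$ for a bordered manifold $\overline Y$. Reflecting $[0,1]\times\mathbb R$ identifies the moduli spaces for $\cH$ and $\overline\cH$, reversing the order of the chords. So
\begin{equation}\label{eq:mirror}
M(\overline\cH)=(M(\cH)^\sigma)^\vee,\qquad Y_2\cup Y_1=-\overline{Y_1}\cup Y_2.
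\end{equation}

A \emph{parity} is a homomorphism $\chi\colon\Z^4\to\Z/2$ with $\chi(\one)=0$ that is non-zero on $[\rho_{12}]$ or on $[\rho_{23}]$. A module \emph{has parity $\chi$} if it has a $\Z/2$-grading which each operation with inputs $a_1,\dots,a_n$ shifts by $\sum\chi[a_i]$.

\begin{lemma}\label{lem:parity}
The module $M(\cH)^\sigma$ has a parity.
\end{lemma}
\begin{proof}
The classes $[\rho_{12}]$ and $[\rho_{23}]$ span a direct summand $H_1(T^2)$ of $\Z^4/\one$. The boundaries of periodic domains span $\ker(H_1(\partial Y)\to H_1(Y))$, which has rank one. So some parity $\chi$ vanishes on them. Then $\chi$ of the boundary multiplicities of a domain depends only on the generators it connects. This grades $M(\cH)$, and $M(\cH)^\sigma$ has parity $\chi\circ\sigma$.
\end{proof}

\section{The type D structure as a weighted module}\label{sec:D}

In this section we prove Theorem~\ref{thm:D}. Fix the diagonals and a parity $\chi$. Let $M$ be any right module so that $L=M^\sigma$ has parity $\chi$, and put $P=M\DT\CFDD$. We will construct an equivalence $E^*L\to\cA\DT P$ by formulas that are independent of $L$. Working with such formulas is what makes the obstruction groups computable.

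\subsection{Natural operations}
Let $\Omega$ be the free algebra over $\kk$ on symbols $\op{a_1,\dots,a_n}^w$, where the $a_i$ are chords with matching idempotents and $(n,w)\ne(0,0)$. Give it the differential
\[
d\op{\vec a}^w=\sum\op{\vec a\,'}^{w'}\op{\vec a\,''}^{w''}+\sum\op{\dots,\mu^{w''}(\dots),\dots}^{w'},\qquad w'+w''=w.
\]
The first sum is over splittings of $\vec a$. A symbol with an idempotent entry is zero, except that $\op{\iota_i}^0=\iota_i$. We omit the superscript when $w=0$, and write $h=\op{\,}^1$, so that $dh=\op W$. A weighted left module is the same as a differential $\Omega$-module, via $\op{\vec a}^wx=m^w(\vec a,x)$.

Adjoin an idempotent cycle $p$ with $p\omega=\omega(p+\chi(\omega))$, where $\chi(\omega)$ is the total parity of the entries of a monomial $\omega$. This gives $\tO=\Omega\oplus\Omega p$. Modules with parity $\chi$ are the $\tO$-modules. An operator on $L$ is \emph{natural} if it is given by an element of $\tO$ independent of $L$. Anything we prove for all $L$ applies to $L=\tO$.

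\begin{lemma}\label{lem:HOmega}
The homology of $\Omega$ has a filtration whose associated graded space is a subquotient of $A/(W)$. This is compatible with the idempotents, and with any grading for which the symbols and $d$ are homogeneous.
\end{lemma}
\begin{proof}
Filter by the energy $\sum|a_i|+4w$. By (b), the associated graded differential involves only splittings, $\mu_2^0$ and $\mu_0^1$. Each energy level is finite-dimensional; filter it by total weight. This removes $\mu_0^1$, and leaves the cobar construction of the tensor product of the bar coalgebra of $A$ with the graded dual of $\F[t]$. By the K\"unneth theorem, its homology is $A\otimes\F[h]/(h^2)$. The next differential is the derivation with $dh=W$. Since $W$ is a central non-zero-divisor, its homology is $A/(W)$.
\end{proof}

Note that $A/(W)$ is spanned by the idempotents and the chords of length at most $4$.

The differential of $\CFDD$ is $\sum\sigma(b)\otimes b$, summed over the chords $b$ of length $1$ or $3$. So $\iota_iP=\iota_{1-i}L$, and after rescaling the definition in~\cite[Section 1.5]{LOT23} reads
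\begin{equation}\label{eq:delta}
\delta(x)=1\otimes m_1^0(x)+\sum t^{w+\sum n_4(b_i)}\,\mu(T)(b_1,\dots,b_k)\otimes m^M(S)(x,\sigma b_1,\dots,\sigma b_k).
\end{equation}
The sum is over chords $b_i$ of length $1$ or $3$, and over the pairs of trees $(S,T)$ in the term $\mathbf p^{k+1,w}$ of the primitive. These satisfy $\dim S+\dim T=k+2w-1$. The operator involving $S$ is natural.

For a chord $b=\rho_{i\dots j}$, put $D_b=D_{i\dots j}=\op{\rho_j,\rho_{j-1},\dots,\rho_i}$. By (b) and (c),
\begin{equation}\label{eq:dD}
dD_b=\sum_{b=b'b''}D_{b''}D_{b'}+\begin{cases}1&\text{if }|b|=4,\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}
We have $\widehat\delta=\delta_0+\xi$, where
\[
\delta_0=1\otimes m_1^0+\sum_{\text{chords }b\in\hA}b\otimes D_b,\qquad \xi=\rho_{123}\otimes\op{\rho_{123}}.
\]
\end{lemma}
\begin{proof}
Modulo $t$ in~\eqref{eq:delta}, we have $w=0$ and $b_i\in\hA$. Then $T$ can have only binary vertices, so $\dim T=0$ and $S$ is a corolla. Thus the sum is $\sum_kc_k\sum b_1\cdots b_k\otimes\op{b_k,\dots,b_1}$ for some $c_k\in\F$. Non-degeneracy of the primitive gives $c_1=1$. The structure equation for $L=\tO$, with~\eqref{eq:dD}, gives $c_2=c_3=1$.
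\end{proof}

By~\eqref{eq:dD}, $\delta_0$ is itself a type $D$ structure over $\hA$. Call it $P_0$.

\subsection{The structure $P_0$}
Define a natural chain map $\gamma\colon L\to\hA\DT P_0$ by
\[
\gamma(x)=\begin{cases}\rho_3\otimes x&x\in\iota_0L,\\ \iota_1\otimes D_1x+\rho_2\otimes D_{12}x+\rho_{23}\otimes D_{123}x&x\in\iota_1L.\end{cases}
\]

\begin{lemma}\label{lem:gamma}
The map $\gamma$ and the inclusion $\hA\DT P_0\to\cA^0\DT P_0$ are quasi-isomorphisms. For each $i$, the maps $m_2(\rho_i,\gamma(\cdot))$ and $\gamma\circ\op{\rho_{i+2}}$ are naturally homotopic.
\end{lemma}
\begin{proof}
For $j\in\Z$ let $Q_j=\iota_jP$, with the idempotent indexed modulo $2$. Consider the operator $\mathfrak m$ that is $m_1^0$ on each $Q_j$ and has components $D_{j+1\dots k}\colon Q_j\to Q_k$ for $k>j$. By~\eqref{eq:dD}, $\mathfrak m^2$ is the identity map $Q_j\to Q_{j+4}$. So $Q=Q_0\oplus\dots\oplus Q_3$ is a complex, and the part of $\mathfrak m$ from $Q$ to $Q_4\oplus\dots\oplus Q_7\cong Q$ is a contraction of it.

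In idempotent $\iota_0$, $\gamma$ is injective with cokernel $Q$, spanned by $\iota_0,\rho_1,\rho_{12},\rho_{123}$. In idempotent $\iota_1$, the cone of $\gamma$ is $Q$. So $\gamma$ is a quasi-isomorphism.

Filter $\cA^0\DT P_0$ by $n_4$ of the algebra factor. Higher operations lower $n_4$, by (b). So each graded piece with $n_4>0$ is a sum of copies of $Q$, spanned by $a,a\rho_1,a\rho_{12},a\rho_{123}$ with $a$ ending in $\rho_4$. Hence the inclusion is a quasi-isomorphism.

For $i=3$, the two maps are equal. For $i=4$ they are also equal, because $\mu_4^0(\rho_4,\rho_3,\rho_2,\rho_1b)=b$. For $i=1$, a homotopy is $x\mapsto\iota_0\otimes x$. For $i=2$, \eqref{eq:dD} shows that
\[
x\mapsto\iota_1\otimes D_{41}x+\rho_2\otimes D_{412}x+\rho_{23}\otimes D_{4123}x
\]
is a homotopy.
\end{proof}

\subsection{Removing the extra term}
The next lemma is the only place where the parity is needed.

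\begin{lemma}\label{lem:phi}
There is a natural homomorphism $\phi\colon P_0\to\hP$ of type $D$ structures over $\hA$ that induces quasi-isomorphisms $\hA\DT P_0\to\hA\DT\hP$ and $\cA^0\DT P_0\to\cA^0\DT\hP$.
\end{lemma}
\begin{proof}
Index the basis of $\hA$ by the consecutive subwords $u$ of $(\rho_3,\rho_2,\rho_1)$, including one empty word for each idempotent of $L$. An endomorphism of $P_0$ is then a family of operators $\psi_u$, and
\[
(\partial\psi)_u=d\psi_u+\sum_{u=u'u''}\bigl(\op{u'}\psi_{u''}+\psi_{u'}\op{u''}\bigr),
\]
where the symbol of an empty word is read as zero. Each gap of $u$, including its two ends, has an idempotent. When $u$ is applied to a homogeneous $x$, each gap also has a parity $s$: that of $x$, plus $\chi$ of the letters to the right of the gap.

Suppose first that $\chi[\rho_{23}]=1$. Let $\psi'_u$ be the sum, over the gaps with idempotent $\iota_0$, of $s$ times the symbol obtained by inserting $\rho_{1234}$ in that gap. In $\partial\psi'$ all the splitting terms cancel. The only non-zero algebra operations that occur are $\rho_{1234}\rho_1=\rho_{12341}$ and $\mu_4^0(\rho_{1234},\rho_3,\rho_2,\rho_1)=\rho_{123}$.

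For a word $u=(v,\rho_1)$, let $s_1$ be the parity of the gap to the left of $\rho_1$. Let $\epsilon_u=1$ for the full word and $\epsilon_u=0$ otherwise, and let $s_0$ be the parity of the leftmost gap of the full word. Then
\[
(\partial\psi')_u=s_1\op{v,\rho_{12341}}+\epsilon_us_0\op{\rho_{123}},
\]
and $\partial\psi'$ vanishes on words not ending in $\rho_1$.

Put $\psi''_u=s_1\bigl(\op{v,\rho_1,W}+\op{v,\rho_1}h\bigr)$ for $u=(v,\rho_1)$, and $\psi''_u=0$ otherwise. Using $dh=\op W$ and $\mu_4^0(\rho_3,\rho_2,\rho_1,W)=\rho_{123}$, we get
\[
(\partial\psi'')_u=s_1\op{v,\rho_{12341}}+\epsilon_us_1\op{\rho_{123}}.
\]
Since $s_0+s_1=\chi[\rho_{23}]=1$, the sum $\psi=\psi'+\psi''$ satisfies $\partial\psi=\xi$. The component of $\psi$ on the empty word vanishes on $\iota_1L$, so $\psi$ followed by $\xi$ is zero. Hence $\phi=1+\psi$ is a homomorphism from $P_0$ to $\hP$.

If $\chi[\rho_{23}]=0$, then $\chi[\rho_{12}]=1$. Reverse all words and apply $\sigma$ to their entries; this again gives $\psi$ with $\partial\psi=\xi$. Now $\psi$ followed by $\xi$ has the single component $s\op{\rho_{123}}\op{\rho_{4123}}$. This is the differential of $s\bigl(\op{\rho_{123},\rho_{2341}}+\op{\rho_{123}}h\bigr)$, which we add to the component of $\psi$ on the full word. Again $\phi=1+\psi$ is a homomorphism.

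Filter the two box products by $n_4$ and then by length. On the graded pieces, the induced map is the identity or $1+s\op c$, for a chord $c$ of length $4$. The operator $\op c^2$ is null-homotopic, being homotopic to $\op c\op W$. So these maps are quasi-isomorphisms.
\end{proof}

\subsection{Gradings}
We use two gradings, indexed by $\kappa\in\{0,1\}$. Let $G_\kappa$ be $\Q\times\Q^2$ with the product
\[
(m;v)(m';v')=(m+m'+\kappa\,v\wedge v';\,v+v'),
\]
and let $\lambda=(1;0)$. Choose vectors $v_i$ with $v_{i+2}=-v_i$ and $v_i\wedge v_{i+1}=\frac12$. Put
\[
\gr(\rho_i)=\bigl(\tfrac{\kappa-2}4;v_i\bigr),\qquad\gr(t)=\lambda^{-2\kappa}.
\]
Then $\mu_n$ has degree $\lambda^{n-2}$. For $\kappa=0$ this follows from (b). For $\kappa=1$, the grading is the image of the big grading of~\cite[Section 2.3]{LOT23} under $(m;\vec n)\mapsto(m+\frac14\sum n_i;\sum n_iv_i)$.

Grade $\tO$ so that its action on $E^*L$ is homogeneous: give $p$ trivial grading, and put
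\[
\gr\op{a_1,\dots,a_n}^w=\lambda^{n-1+2\kappa w}\gr(Ea_1)\cdots\gr(Ea_n).
\]
Put $\eta_0=(\frac{2+\kappa}4;v_1)$ and $\eta_1=(\frac{2-\kappa}4;v_1)$. For $b\in A\iota_i$ and $\omega\in\tO$, set $\gr(b\otimes\omega)=\gr(b)\eta_i\gr(\omega)$.

\begin{lemma}\label{lem:homog}
For both values of $\kappa$, $\delta_0$ has degree $\lambda^{-1}$ and $\gamma$ preserves the grading. For $\kappa=1$, $\delta$ has degree $\lambda^{-1}$ and $\phi$ preserves the grading.
\end{lemma}
\begin{proof}
If $\gr(b)=(m;v)$, then $\gr(b)\,(c;v_1)\gr(Eb)=(c+2m+2\kappa\,v\wedge v_1;v_1)$. A chord of length $3$ has the vector of its middle letter, and has $m=\frac14$ when $\kappa=1$. Substituting shows that, for $b\in\iota_iA\iota_j$,
\[
\lambda^{-2\kappa n_4(b)}\gr(b)\,\eta_j\gr(Eb)=\lambda^{-1}\eta_i
\]
whenever $|b|=1$, or $|b|=3$ and $\kappa=1$. The claim about $\delta_0$ follows.

For $\kappa=1$, the operation associated to a tree has degree $\lambda^{\dim}$. So a term of~\eqref{eq:delta} has degree $\lambda^{\dim S+\dim T-2w-k}=\lambda^{-1}$.

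The claim about $\gamma$ follows from $\eta_1=\gr(\rho_3)^{-1}$. The claim about $\phi$ follows from its formula, since for $\kappa=1$ chords of length $4$ have trivial grading and $\gr(h)=\lambda$.
\end{proof}

\subsection{The obstruction groups}
Let $\cK$ be the complex of natural morphisms $E^*L\to\cA\DT P$. An element assigns to each sequence of chords $(a_1,\dots,a_n)$, $n\geq0$, an element of $(A\otimes\tO)[[t]]$. It has \emph{degree $j$} if this element always has grading $\lambda^{j+n}\gr(a_1)\cdots\gr(a_n)$. The differential lowers degree by one. The quotient $\cK/t$ is the complex of natural morphisms to $\cA^0\DT\hP$. Let $\cK_0$ be the complex of natural morphisms to $\cA^0\DT P_0$.

Both $\cK/t$ and $\cK_0$ have a complete decreasing filtration by the total length $\ell$ of the inputs. Consequently, a cycle of degree $j$ is a boundary as soon as the graded pieces have no homology in degree $j$.

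\begin{lemma}\label{lem:obstruction}
For $\kappa=1$, the graded pieces of $\cK/t$ have no homology in positive degree. For $\kappa=0$, the graded pieces of $\cK_0$ with $\ell\neq1$ have no homology in degree $-1$.
\end{lemma}
\begin{proof}
The $\ell$th graded piece consists of maps from the length $\ell$ part of the bar complex of $A$ to the target. Since $A$ is a quadratic monomial algebra, $\Tor^A(\kk,\kk)$ is spanned by the words $u=(\rho_i,\rho_{i-1},\dots,\rho_{i-\ell+1})$. By Lemmas~\ref{lem:gamma} and~\ref{lem:phi} applied to $L=\tO$, the target has the same graded homology as $\tO=\Omega\oplus\Omega p$.

By Lemma~\ref{lem:HOmega}, a class of degree $j$ therefore requires a word $u$ and a basis element $c$ of $A/(W)$, with the same idempotents, so that
\[
\gr(c)=\lambda^{j+\ell}\gr(\rho_i)\cdots\gr(\rho_{i-\ell+1}).
\]
The product of the gradings of four consecutive letters of $u$ is $\lambda^{-2}$. Write $\ell=4q+r$ with $0\le r\le3$. Comparing idempotents and vectors leaves only these possibilities:
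\[
\begin{array}{ccc}
\toprule
r&c&j\\
\midrule
0&\text{an idempotent}&-2q\\
0&\text{a chord of length }4&2\kappa-2-2q\\
1&\rho_i&-1-2q\\
3&\rho_{i-2}\rho_{i-1}\rho_i&2\kappa-3-2q\\
\bottomrule
\end{array}
\]
There is none with $r=2$, because $v_i+v_{i-1}$ is neither $0$ nor $\pm(v_i+v_{i+1})$. Both statements can be read off from the table.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
By Lemma~\ref{lem:parity}, the discussion above applies to $M=M(\cH)$.

First we extend $\gamma$ to a cycle $g_0\in\cK_0$ of degree $0$ in both gradings, by induction on $\ell$. The obstruction at each stage has degree $-1$. It vanishes for $\ell=1$ by Lemma~\ref{lem:gamma}, and for $\ell>1$ by Lemma~\ref{lem:obstruction}.

Now take $\kappa=1$. The composite $(\id\DT\phi)\circ g_0$ is a cycle of degree $0$ in $\cK/t$. Suppose it has been lifted to an element $g\in\cK$ of degree $0$ with $\partial g\equiv0$ modulo $t^k$, where $k\geq1$. The coefficient of $t^k$ in $\partial g$ is a cycle in $\cK/t$ of degree $2k-1>0$. By Lemma~\ref{lem:obstruction} it is a boundary, so we can correct $g$ at order $t^k$.

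In the limit we obtain a homomorphism $g\colon E^*L\to\cA\DT P$. Modulo $t$ it is a quasi-isomorphism, by Lemmas~\ref{lem:gamma} and~\ref{lem:phi}. So it is a homotopy equivalence, by Lemma~\ref{lem:lift}. Finally, $E^*L=M(E\cH)^\sigma$.
\end{proof}

\begin{corollary}\label{cor:trace}
Let $\cH$ be admissible, and put $P=\CFD(\cH)$ and $M'=M(E\overline\cH)$. There is a chain map $\varepsilon\colon M'\DT P\to R$ whose reduction $\widehat\varepsilon$ has the following property. For every finite-dimensional $A_\infty$-module $N$ over $\hA$, the pairing
\[
\Mor_{\hA}(N,\widehat M')\otimes(N\DT\hP)\to\F,\qquad f\otimes u\mapsto\widehat\varepsilon\bigl((f\DT\id)(u)\bigr),
\]
is perfect on homology.
\end{corollary}
\begin{proof}
By~\eqref{eq:mirror}, $M'=(E^*L)^\vee$. Let $g'$ be a homotopy inverse to $g$, and let $\varepsilon$ be the composite
\[
M'\DT P\xrightarrow{\;j\;}M'\otimes_\cA(\cA\DT P)\xrightarrow{\id\otimes g'}M'\otimes_\cA E^*L\longrightarrow R,
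\]
where the last map is evaluation. The complex $\Mor_{\hA}(N,\widehat M')$ is the dual of $N\otimes_{\hA}E^*L$. The pairing evaluates $f$ on the image of $u$ under
\[
N\DT\hP\xrightarrow{\;j\;}N\otimes_{\hA}(\hA\DT\hP)\xrightarrow{\id\otimes g'}N\otimes_{\hA}E^*L.
\]
The first map is a quasi-isomorphism by Lemma~\ref{lem:j}. So is the second, because $\hA\DT\hP\to\cA^0\DT\hP$ is a quasi-isomorphism by Lemmas~\ref{lem:gamma} and~\ref{lem:phi}.
\end{proof}

\section{Holomorphic triangles}\label{sec:triangles}

Fix a bounded type $D$ structure $P$. In this section we construct triangle maps between the complexes $M(\cH)\DT P$, study connected sums with $S^1\times S^2$, and show that a certain triangle map is a quasi-isomorphism when $U=0$.

It is convenient to use the module $\CFA_{nu}(\cH)$ of~\cite[Section 5]{LOT23}. Its operations are direct counts of curves, but need not be $U$-linear in the algebra inputs. Let $C(\cH)$ be the completed box product $\CFA_{nu}(\cH)\DT P$, formed over $\kk$. It is a finitely generated free complex over $R$.

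\begin{lemma}\label{lem:nu}
There is an isomorphism $C(\cH)\cong M(\cH)\DT P$ that is the identity modulo $U$.
\end{lemma}
\begin{proof}
In~\cite[Section 6]{LOT23}, $\CFA_{nu}$ and $\CFA$ are the restrictions of one module $\CFA_g$ along two homomorphisms $\cA_-\to\cA_-^g$. Both are sections of a strict surjection $\Pi\colon\cA_-^g\to\cA_-$ with acyclic kernel. Pushing $P$ forward along them gives type $D$ structures $\delta'$ and $\delta''$ over $\cA_-^g$.

Define the order of $U^rb$ to be $r+n_4(b)$. In the complex of morphisms from $\delta'$ to $\delta''$, consider the subcomplex of elements of positive order killed by $\Pi$. It is acyclic, because it is complete for the order filtration, $\widehat\delta$ is nilpotent, and $\ker\Pi$ is acyclic in each order. It contains $\partial(\id)=\delta'+\delta''$. So there is a homomorphism $\id+k$ with $k$ of positive order. Tensor it with $\CFA_g$.
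\end{proof}

\subsection{The triangle map}
Consider a triple $(\Sigma,\al,\be,\ga,z)$ so that $(\Sigma,\al,\be,z)$ and $(\Sigma,\al,\ga,z)$ are bordered Heegaard diagrams. Call it \emph{admissible} if every non-zero triply periodic domain that vanishes near $\partial\Sigma$ has coefficients of both signs. Then $(\overline\Sigma,\be,\ga,z)$ is a weakly admissible closed diagram.

When $U=0$, counting triangles gives a chain map $y\mapsto\widehat f_y$ from $\CFa(\be,\ga)$ to $\Mor_{\hA}(\CFAa(\al,\be),\CFAa(\al,\ga))$; see~\cite{LOT16}. Up to homotopy, it does not depend on the almost complex structures.

\begin{proposition}\label{prop:triangle}
Fix an admissible triple, and tailored families of almost complex structures for $(\al,\be)$ and $(\al,\ga)$. There is a chain map
\[
F\colon C(\al,\be)\otimes_R\CF(\be,\ga)\to C(\al,\ga)
\]
whose reduction modulo $U$ is $u\otimes y\mapsto(\widehat f_y\DT\id)(u)$.
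\end{proposition}
\begin{proof}
The construction parallels that of the handleslide maps in~\cite[Section 5.4]{LOT23}. There the third vertex lies between two $\alpha$-edges, and chords can escape into it. Here it lies between $\be$ and $\ga$, which avoid the puncture, so this difficulty does not arise.

\emph{Step 1. Almost complex structures.}
Let $\Delta$ be a triangle with edges $e_\alpha,e_\beta,e_\gamma$. Consider configurations of $n$ points on $e_\alpha$, labeled by energies, and $w$ interior points. They are compactified by the associaplex with $n+3$ boundary points. A point of the compactification consists of one triangle, chains of strips at its three vertices, and trees of disks attached along the edges.

Choose a coherent family of almost complex structures over these spaces. We require it to be split near the puncture, and split and sufficiently pinched near each marked point of $e_\alpha$. On $\alpha\beta$- and $\alpha\gamma$-strips it is to agree with the given families, and on $\beta\gamma$-strips with a fixed generic $\mathbb R$-invariant structure. Such a family is built by induction on energy and on the number of marked points, since the space of choices is contractible~\cite[Section 3.2.1]{LOT23}. As in~\cite[Section 3.5]{LOT23}, we choose it generically. Then the moduli spaces of triangles are transversely cut out, as are the spaces of boundary degenerations attached to the marked points of rigid triangles.

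\emph{Step 2. The counts.}
Let $\vec a$ be a sequence of basic algebra elements, that is, elements $U^r\rho$, or $U^r\iota_i$ with $r>0$. Define
\[
f^w(x,\vec a;y)=\sum_{x',B}\#\mathcal M^B(x,y,x';\vec a;w)\,U^{n_z(B)+r(\vec a)}\,x'.
\]
Here $\mathcal M^B$ is the space of embedded holomorphic triangles with asymptotics $\vec a$ along $e_\alpha$ and with $w$ simple orbits. The sum is over zero-dimensional spaces, and $r(\vec a)$ is the total power of $U$ in $\vec a$. We let $f^w$ vanish if some input is an idempotent. The data $(\vec a,w)$ fix the multiplicities of $B$ near $\partial\Sigma$, so by admissibility only finitely many $B$ occur.

\emph{Step 3. Limits.}
Take a sequence in a moduli space of dimension $d\leq1$. By the compactness argument of~\cite[Section 3.7]{LOT23}, a subsequence converges to a tree of curves, exactly one of which lies over a triangle. Give that component a marked point wherever a tree is attached along $e_\alpha$, labeled by the algebra element at the node. The index is computed by the Maslov index in the symmetric product, and is additive~\cite[Section 3.3]{LOT23}. So $d$ is the dimension $d_0\geq0$ of the moduli space of the triangle component, plus the following contributions.
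\begin{enumerate}
\item Each level of strips contributes its index, which is at least $1$.
\item A sphere, or a disk with boundary on a single Heegaard torus, covers $\Sigma$ and contributes at least $2$. This includes disks along $e_\beta$ or $e_\gamma$ that carry orbits. A collision of orbits or an interior node also contributes $2$.
\item A tree attached along $e_\alpha$ contributes at least $1$. Equality holds only for a collision of two adjacent marked points, an orbit curve, or a single boundary degeneration of index $2$. The last is simple if the label at the node is $U^r\iota_i$, and composite otherwise.
\end{enumerate}
Item (3) is Steps 2--4 of~\cite[Section 3.7]{LOT23}. It rests on the fact that, for pinched structures, boundary degenerations have index at least $2$~\cite[Section 3.4]{LOT23}. It involves only the components over the tree, so the other two edges play no role. Other boundary nodes are excluded by boundary monotonicity.

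It follows that the spaces with $d=0$ are finite. If $d=1$, each end consists of a rigid triangle together with one strip of index $1$ or one of the configurations in (3).

\emph{Step 4. The relation.}
The gluing results of~\cite[Section 3.6]{LOT23} are local at the node, and need only that the pieces be transversely cut out. Together with the usual gluing at the $\beta\gamma$-vertex~\cite[Appendix A]{Lip06}, they show that each such configuration accounts for an odd number of ends.

By~\cite[Section 4]{LOT23}, the configurations in (3) are counted by the operations $\mu^w$. A rigid $\beta\gamma$-strip has no boundary marked points, and generically meets the puncture in $n_z$ simple orbits. So these strips are counted by the differential of $\CF(\be,\ga)$, with weight equal to the power of $U$. Counting ends gives
\[
\sum m\bigl(f(x,\vec a\,';y),\vec a\,''\bigr)+\sum f\bigl(m(x,\vec a\,'),\vec a\,'';y\bigr)+\sum f(x,\dots,\mu(\dots),\dots;y)+f(x,\vec a;\partial y)=0
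\]
in each total weight.

Define $F$ by feeding the iterates of $\delta$ into $f^w$ and summing over $w$. The sum is finite modulo each power of $U$, because $P$ is bounded. The terms involving $\mu$ cancel by the structure equation of $P$, so $F$ is a chain map. Modulo $U$, only triangles with $n_z=0$ remain.
\end{proof}

\subsection{Connected sums with $S^1\times S^2$}
Let $(S,\al^0,\be^0)$ be the standard diagram for $\#^k(S^1\times S^2)$, in which each curve of $\be^0$ is a translate of a curve of $\al^0$ meeting it twice. Let $V$ be the span of its generators, with top generator $\Theta^+$ and bottom generator $\Theta^-$. Let $\cH^+$ be the connected sum of $\cH$ with this diagram, at a point $q$ in the region of $z$. A domain with $n_z=0$ splits as a domain in $\cH$ plus a domain in $S$. Hence $\CFAa(\cH^+)=\CFAa(\cH)\otimes V$.

\begin{lemma}\label{lem:stab}
For each $n$ there is a tailored family for $\cH^+$ with the following properties. In $C(\cH^+)/U^n$, the generators involving $\Theta^+$ span a subcomplex $C^+$, and those involving $\Theta^-$ span a quotient complex $C^-$. Each of $C^\pm$ is homotopy equivalent to $C(\cH)/U^n$. Modulo $U$ and up to homotopy, these equivalences are induced by equivalences of $\hA$-modules.
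\end{lemma}
\begin{proof}
Only finitely many triples $(B,\vec a,w)$ can contribute modulo $U^n$. Choose a tailored family for $\cH$, using a pinching function that is also sufficient for $\cH^+$. We may assume that the pinching takes place close to the $\alpha$-arcs, and that the family is constant and split near $q$. Attach $S$ by a neck of length $T$, and make the resulting family tailored by a perturbation that tends to zero as $T\to\infty$.

Let $B=B_1\#B_0$ have index $1$ and connect $x\otimes\theta$ to $x'\otimes\theta'$. The index formula~\cite[Section 3.3]{LOT23} gives
\[
1=\ind(B_1,\vec a,w)+\gr(\theta)-\gr(\theta'),
\]
where $\gr$ is the Maslov grading on $V$. Suppose that $\theta\neq\theta'$, and that $\theta=\Theta^+$ or $\theta'=\Theta^-$. Then $\ind(B_1,\vec a,w)\leq0$.

If $B$ has holomorphic representatives for arbitrarily large $T$, they converge to a possibly broken curve for $\cH$ representing $(B_1,\vec a,w)$; compare~\cite[Section 12]{Lip06} and~\cite[Section 5.5]{LOT23}. By the list in Step 3 above, any non-trivial such curve has positive index. So $B_1=0$, $\vec a$ is empty and $w=0$. Then $B$ is one of the thin bigons in $S$, and these cancel in pairs. Thus $C^\pm$ exist for large $T$.

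Let $\ga^0\subset S$ be curves dual to both $\al^0$ and $\be^0$, and let $\be'$ be a small translate of $\be$. The diagram $\cH^{st}$ with curves $\al\cup\al^0$ and $\be'\cup\ga^0$ is a stabilization of $\cH$. The curves $\be\cup\be^0$ and $\be'\cup\ga^0$, in either order, form the standard diagram for a connected sum of copies of $S^1\times S^2$. Its top generator is a cycle. So Proposition~\ref{prop:triangle} gives chain maps
\[
C^+\to C(\cH^{st})/U^n\qquad\text{and}\qquad C(\cH^{st})/U^n\to C^-.
\]

Modulo $U$, the domains split. Each map is then induced by the triangle map for $(\al,\be,\be')$ or $(\al,\be',\be)$, which is a homotopy equivalence~\cite{LOT18}, tensored with a triangle map in $S$. The latter sends $\Theta^+$ to the unique generator in the first case, and the unique generator to $\Theta^-$ in the second~\cite{OS06}. So both maps are equivalences, by Lemma~\ref{lem:lift}. Finally, $C(\cH^{st})\simeq C(\cH)$ by Lemma~\ref{lem:nu} and the invariance of $\CFA$.
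\end{proof}

\subsection{The amalgamated triple}\label{sec:hat}
Let $\cH_L$ and $\cH_R$ be diagrams for bordered manifolds $Y_L$ and $Y_R$, with $\beta$-circles $\be_L$ and $\be_R$. Write their Heegaard surfaces as $T\#S_L$ and $T\#S_R$. Here $T$ is the punctured torus containing the arcs $\al^a$, and $S_L$ and $S_R$ contain the circles $\al_L^c$ and $\al_R^c$. We may assume that the disk of $T$ at which $S_R$ is attached lies in the region of $z$ in $\cH_L$, and vice versa. Put
\[
\Sigma=T\#S_L\#S_R,\qquad\al=\al^a\cup\al_L^c\cup\al_R^c,\qquad\be=\be_L\cup(\al_R^c)',\qquad\ga=(\al_L^c)'\cup\be_R,
\]
where primes denote translates. Then $(\al,\be)$ is $\cH_L^+$, $(\al,\ga)$ is $\cH_R^+$, and $(\overline\Sigma,\be,\ga)$ represents $-Y_L\cup Y_R$.

The only triply periodic domains whose boundaries avoid $\be_L\cup\be_R$ are combinations of the thin ones. So the triple becomes admissible after winding $\be_L$ in $\cH_L$ and $\be_R$ in $\cH_R$, as in~\cite[Section 5]{OS04}.

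Let $\pi_-$ be the coefficient of $\Theta^-$. Define
\[
\Phi\colon\CFa(\be,\ga)\to\Mor_{\hA}\bigl(\CFAa(\cH_L),\CFAa(\cH_R)\bigr),\qquad\Phi(y)=\pi_-\circ\widehat f_y\circ(\,\cdot\otimes\Theta^+).
\]

\begin{proposition}\label{prop:hat}
The map $\Phi$ is a quasi-isomorphism.
\end{proposition}
\begin{proof}
By~\cite[Theorem 1]{LOT11}, the homology of the target is isomorphic to $\HFa(-Y_L\cup Y_R)$. So it suffices to show that $\Phi$ is injective on homology.

Let $Y_0$ be a second copy of $Y_L$, and let $\cH_0=(\Sigma_0,\al_0,\be_0)$ be an admissible diagram for $-Y_0$. Consider the closed triple
\[
\mathcal T=(\Sigma\cup\Sigma_0,\ \al\cup\al_0,\ \be\cup\be_0,\ \ga\cup\be_0').
\]
Its three boundary manifolds are $-Y_0\cup Y_L$, $-Y_L\cup Y_R$ and $-Y_0\cup Y_R$, each summed with copies of $S^1\times S^2$ at the basepoint. Let $F_{\mathcal T}$ be its triangle map, and define
\[
G\colon\HFa(-Y_0\cup Y_L)\otimes\HFa(-Y_L\cup Y_R)\to\HFa(-Y_0\cup Y_R)
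\]
by $G(u\otimes y)=\pi_-F_{\mathcal T}(u\otimes\Theta^+,y\otimes\Theta^+)$.

The pairing theorem for polygons~\cite[Theorem 5]{LOT16} identifies $F_{\mathcal T}(\cdot,y\otimes\Theta^+)$ with $\widehat f_y\DT\id_{\CFDa(\cH_0)}$. The equivalences in that theorem count curves with $n_z=0$, so they respect the tensor factors $V$. Hence $G(\cdot\otimes y)$ is the map induced by $\Phi(y)\DT\id$. It therefore suffices to find $u_0$ with $G(u_0\otimes y)=y$ for all $y$.

Given 3-manifolds $Z_1,Z_2,Z_3$ with the same boundary $\mathcal F$, let
\[
X(Z_1,Z_2,Z_3)=(\Delta\times\mathcal F)\cup\bigcup_i(e_i\times Z_i),
\]
where the $e_i$ are the edges of $\Delta$. Equip it with a trivalent graph in $\Delta\times\{z\}$ joining the three vertices. We claim that $G$ is the map of the graph cobordism $X(Y_0,Y_L,Y_R)$.

Suppose we remove a neighborhood $\nu$ of a properly embedded arc from $Z_1$, and attach it as a 1-handle to each of $Z_2$ and $Z_3$. Call the results $Z_i'$. We can write
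\[
X(Z_1,Z_2,Z_3)=\bigl(I\times(-Z_2\cup Z_3)\bigr)\cup(e_1\times\nu)\cup(e_1\times Z_1').
\]
The first two pieces form the 1-handle cobordism from $-Z_2\cup Z_3$ to $-Z_2'\cup Z_3'$, which is $(-Z_2\cup Z_3)\#(S^1\times S^2)$. So $X(Z_1,Z_2,Z_3)$ is $X(Z_1',Z_2',Z_3')$ with this cobordism attached.

Apply this to the cocores of the 2-handles attached along $\al_L^c$ in $Y_L$, along $\al_R^c$ in $Y_R$, and along $\be_0$ in $Y_0$. The last are extended to the boundary near $z$. What remains is the three handlebodies of $\mathcal T$. Thus $X(Y_0,Y_L,Y_R)$ is the 4-manifold of $\mathcal T$, with 1-handles added at its incoming ends and 3-handles at its outgoing end.

The maps of these handles are $\cdot\otimes\Theta^+$ and $\pi_-$. The graph cobordism map of the 4-manifold of a Heegaard triple is the triangle map~\cite[Theorem 7.1]{Zem21a}. The claim now follows from the composition law~\cite{Zem15}, summed over $\mathrm{spin}^c$ structures.

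Let $u_0$ be the class defined by $I\times Y_L$, viewed as a cobordism from the empty set to the double $-Y_0\cup Y_L$. Gluing this to $X(Y_0,Y_L,Y_R)$ gives the product $I\times(-Y_L\cup Y_R)$. The graph becomes a vertical arc with one trivial strand attached. This cobordism induces the identity~\cite{Zem15}, so $G(u_0\otimes y)=y$.
\end{proof}

\section{Proof of the first pairing theorem}\label{sec:pairing}

We now combine the functional of Section~\ref{sec:D} with the triangle map.

\begin{proposition}\label{prop:box}
There is a homotopy equivalence $\CFAc(Y_2)\DT\CFD(Y_1)\simeq\CF(Y_2\cup EY_1)$.
\end{proposition}
\begin{proof}
Choose an admissible diagram $\cH_1$ for $Y_1$, and let $P=\CFD(\cH_1)$, which is bounded. Form the amalgamated triple with $Y_L=Y_2$ and $Y_R=E\overline{Y_1}$. By invariance of $\CFA$ and Lemma~\ref{lem:nu}, the left side of the proposition is homotopy equivalent to $C(\cH_L)$. In the same way, Corollary~\ref{cor:trace} gives a functional $\varepsilon$ on $C(\cH_R)$ with the non-degeneracy property stated there.

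Fix $n$ and work modulo $U^n$. Use the families of Lemma~\ref{lem:stab} for $(\al,\be)=\cH_L^+$ and for $(\al,\ga)=\cH_R^+$. Consider the chain map
\[
C^+\otimes\CF(\be,\ga)\xrightarrow{\;F\;}C(\al,\ga)\longrightarrow C^-\simeq C(\cH_R)\xrightarrow{\;\varepsilon\;}R/U^n.
\]
Modulo $U$, and up to homotopy, it is
\[
u\otimes y\mapsto\widehat\varepsilon\bigl((e\circ\Phi(y)\DT\id)(u)\bigr),
\]
where $e$ is a homotopy equivalence of $\hA$-modules. By Proposition~\ref{prop:hat} and Corollary~\ref{cor:trace}, this pairing is perfect on homology. So Lemmas~\ref{lem:lift} and~\ref{lem:stab} give
\[
C(\cH_L)/U^n\simeq C^+\simeq\CF(\be,\ga)^\vee/U^n.
\]

A finitely generated free complex over $R$ is a direct sum of $r$ copies of $R$ and of cones of maps $U^{k_i}\colon R\to R$. Modulo $U^n$, its homology has dimension $nr+2\sum\min(k_i,n)$. These numbers, for all $n$, determine $r$ and the positive $k_i$. Hence $C(\cH_L)\simeq\CF(\be,\ga)^\vee$.

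Finally, $\CF(\be,\ga)^\vee$ is the Floer complex of $-(-Y_2\cup E\overline{Y_1})$. By~\eqref{eq:mirror}, this manifold is $Y_2\cup EY_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:first}]
Apply Proposition~\ref{prop:box}, Lemma~\ref{lem:j} and Theorem~\ref{thm:D} to $EY_1$. This gives
\[
\CF(Y_2\cup Y_1)\simeq M(Y_2)\DT\CFD(EY_1)\simeq M(Y_2)\otimes_\cA M(Y_1)^\sigma.
\]
By~\eqref{eq:mirror}, $\Mor_\cA(M(Y_1),M(Y_2))$ is the dual of $M(Y_1)\otimes_\cA M(\overline{Y_2})^\sigma$. So it is homotopy equivalent to $\CF(-Y_2\cup Y_1)^\vee=\CF(-Y_1\cup Y_2)$.
\end{proof}

\section{Mutation and the second pairing theorem}\label{sec:mutation}

It remains to remove the involution from Proposition~\ref{prop:box}. We do this by combining conjugation symmetry with Zemke's gluing formula, which we recall first.

\begin{theorem}[Zemke~\cite{Zem21b,Zem23}]\label{thm:Zemke}
To a 3-manifold $Y$ with torus boundary and an oriented basis $(\mu,\lambda)$ of $H_1(\partial Y)$, there is associated a type $D$ module $\mathcal X(Y,\mu,\lambda)$ over the knot surgery algebra, well-defined up to homotopy equivalence. If $Y_1$ and $Y_2$ are glued by identifying $\mu_1$ with $\mu_2$ and $\lambda_1$ with $-\lambda_2$, then $\CF$ of the result is homotopy equivalent to the box product of $\mathcal X(Y_1,\mu_1,\lambda_1)$ with a type $A$ module that depends only on $(Y_2,\mu_2,\lambda_2)$.
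\end{theorem}

We also need the definition of $\mathcal X$ from~\cite{Zem23}. Let $Z$ be the Dehn filling of $Y$ along $\mu$, and let $K\subset Z$ be its core, oriented and framed by $\lambda$. Take a diagram $(\Sigma,\al,\be_0,w,z)$ for $K$ in which $w$ and $z$ are separated only by a meridian in $\be_0$. Let $\be_1$ be obtained by isotoping this meridian off the short arc from $w$ to $z$. The module consists of
\begin{itemize}
\item the knot Floer complex $C$ of $(\al,\be_0,w,z)$, with one variable for each basepoint;
\item the complex $B$ of $(\al,\be_1)$, with coefficients in $\F[T^{\pm1}]$ twisted by $K$; and
\item two triangle maps $v$ and $h$, from the two localizations of $C$ to $B$.
\end{itemize}
At $T=1$ the two localizations are $\CF(Z,w)$ and $\CF(Z,z)$, and $v$ and $h$ are the change-of-diagram maps from $\be_0$ to $\be_1$ for these two basepoints. So at $T=1$ the \emph{flip map} $v^{-1}h$ is the equivalence
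\[
\Psi_\alpha\colon\CF(Z,z)\to\CF(Z,w)
\]
that moves the basepoint along the arc of $K$ in the $\alpha$-handlebody. As in~\cite{OS11}, the module is graded by relative $\mathrm{spin}^c$ structures. The variable $T$ shifts this grading by $\mu$, $v$ preserves it, and $h$ shifts it by $\lambda$.

\begin{lemma}\label{lem:conj}
If $\mu$ has infinite order in $H_1(Y)$, then $\mathcal X(Y,-\mu,-\lambda)\simeq\mathcal X(Y,\mu,\lambda)$.
\end{lemma}
\begin{proof}
Since $\mu$ has infinite order, the grading determines all powers of $T$ in $v$ and $h$, and in homogeneous homotopies. Use $v$ to replace $B$ by a localization of $C$. Changing $h$ by a homotopy changes the module by an isomorphism. So the homotopy type of $\mathcal X(Y,\mu,\lambda)$ is determined by the relatively $H_1(Y)$-graded complex $C$, the classes $\mu$ and $\lambda$, and the homotopy class of $\Psi_\alpha$. By naturality, these data can be computed from any diagram $(\Sigma,\al,\be,w,z)$ for $K$.

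The basis $(-\mu,-\lambda)$ corresponds to $K$ with the reversed orientation. This knot is represented by $(-\Sigma,\be,\al,w,z)$, whose knot Floer complex is canonically equal to $C$. Under this identification the relative $H_1(Y)$-grading changes sign, as do $\mu$ and $\lambda$. So the rule that assigns powers of $T$ is unchanged.

The identification commutes with the maps for Heegaard moves and diffeomorphisms, and it exchanges the two handlebodies. So the flip map of the reversed knot is the map $\Psi_\beta$ that moves the basepoint along the other arc of $K$.

The maps $\Psi_\alpha$ and $\Psi_\beta$ differ by the action of the loop $K$ on $\CF(Z,w)$. By~\cite[Theorem D]{Zem15}, a loop acts up to homotopy by $\id+\Phi_w\circ A_{[K]}$. Here $\Phi_w$ is the formal derivative of the differential with respect to $U$, and $A$ is the action of $H_1(Z)/\mathrm{Tors}$. Since $\mu$ has infinite order in $H_1(Y)$, the class $[K]\in H_1(Z)$ is torsion. Hence $A_{[K]}\simeq0$ and $\Psi_\alpha\simeq\Psi_\beta$.
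\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mutation}]
Choose an oriented basis $(\mu_1,\lambda_1)$ for $H_1(\partial Y_1)$ so that $\mu_1$ is not the rational longitude. Let $(\mu_2,\lambda_2)$ be the basis for $H_1(\partial Y_2)$ that corresponds to $(\mu_1,-\lambda_1)$ in $Y_2\cup Y_1$. The manifold $Y_2\cup EY_1$ is obtained by replacing $(\mu_1,\lambda_1)$ with $(-\mu_1,-\lambda_1)$. So the result follows from Theorem~\ref{thm:Zemke} and Lemma~\ref{lem:conj}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
The first equivalence is Proposition~\ref{prop:box} combined with Theorem~\ref{thm:mutation}. The second is the reassociation from~\cite[Section 7.2]{LOT23} recalled in Section~\ref{sec:invariants}.
\end{proof}

\begin{thebibliography}{Zem21b}
\bibitem[Aur10]{Aur10} D.~Auroux, \emph{Fukaya categories of symmetric products and bordered Heegaard-Floer homology}, J. G\"okova Geom. Topol. \textbf{4} (2010).
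\bibitem[Coh23]{Coh23} J.~Cohen, \emph{Composition maps in Heegaard Floer homology}, arXiv:2301.08882.
\bibitem[Han23]{Han23} J.~Hanselman, \emph{Knot Floer homology as immersed curves}, arXiv:2305.16271.
\bibitem[HKK17]{HKK17} F.~Haiden, L.~Katzarkov and M.~Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{126} (2017).
\bibitem[HRW22]{HRW22} J.~Hanselman, J.~Rasmussen and L.~Watson, \emph{Heegaard Floer homology for manifolds with torus boundary: properties and examples}, arXiv:1810.10355.
\bibitem[Lip06]{Lip06} R.~Lipshitz, \emph{A cylindrical reformulation of Heegaard Floer homology}, Geom. Topol. \textbf{10} (2006).
\bibitem[LOT11]{LOT11} R.~Lipshitz, P.~Ozsv\'ath and D.~Thurston, \emph{Heegaard Floer homology as morphism spaces}, Quantum Topol. \textbf{2} (2011).
\bibitem[LOT16]{LOT16} \bysame, \emph{Bordered Floer homology and the spectral sequence of a branched double cover II: the spectral sequences agree}, J. Topol. \textbf{9} (2016); arXiv:1404.2894.
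\bibitem[LOT18]{LOT18} \bysame, \emph{Bordered Heegaard Floer homology}, Mem. Amer. Math. Soc. \textbf{254} (2018).
\bibitem[LOT20]{LOT20} \bysame, \emph{Diagonals and A-infinity tensor products}, arXiv:2009.05222.
\bibitem[LOT21]{LOT21} \bysame, \emph{A bordered $\mathit{HF}^-$ algebra for the torus}, arXiv:2108.12488.
\bibitem[LOT23]{LOT23} \bysame, \emph{Bordered $\mathit{HF}^-$ for three-manifolds with torus boundary}, arXiv:2305.07754.
\bibitem[OS04]{OS04} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and topological invariants for closed three-manifolds}, Ann. of Math. (2) \textbf{159} (2004).
\bibitem[OS06]{OS06} \bysame, \emph{Holomorphic triangles and invariants for smooth four-manifolds}, Adv. Math. \textbf{202} (2006).
\bibitem[OS11]{OS11} \bysame, \emph{Knot Floer homology and rational surgeries}, Algebr. Geom. Topol. \textbf{11} (2011).
\bibitem[Xiu15]{Xiu15} Y.~Xiu, \emph{Elliptic involution on knot complements}, arXiv:1511.02298.
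\bibitem[Zem15]{Zem15} I.~Zemke, \emph{Graph cobordisms and Heegaard Floer homology}, arXiv:1512.01184.
\bibitem[Zem21a]{Zem21a} \bysame, \emph{Duality and mapping tori in Heegaard Floer homology}, J. Topol. \textbf{14} (2021).
\bibitem[Zem21b]{Zem21b} \bysame, \emph{Bordered manifolds with torus boundary and the link surgery formula}, arXiv:2109.11520.
\bibitem[Zem23]{Zem23} \bysame, \emph{A general Heegaard Floer surgery formula}, arXiv:2308.15658.
\end{thebibliography}

\end{document}
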